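# On classification of holomorphic automorphic products of bounded weight

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study holomorphic automorphic (Borcherds) products on the lattices $2H\oplus L$, where $H$ is the even unimodular hyperbolic plane and $L$ is any even positive definite lattice. We assume neither reflectivity nor singular weight. We prove that, for every $k$, the products of weight at most $k$ on all these lattices are obtained from a finite set of products by restriction and multiplication. As an example, for fixed $k\ge 3/2$ there are $O(t^{k-1+\varepsilon})$ paramodular products of weight $k$ and level $t$, and all but $O(t^{k-3/2+\varepsilon})$ of them are restrictions of products of singular weight.

## 0. Introduction

Denominator functions of affine Kac–Moody algebras are Jacobi forms with product expansions. There are finitely many in each weight, but their specializations give infinite families of theta blocks [10]. Their hyperbolic counterparts are the automorphic products of Borcherds [1], [2], which give denominator functions of Lorentzian Kac–Moody algebras. Finiteness theorems for these products, with the lattice allowed to vary, have been proved under one of two assumptions.

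1) *The product is reflective*, i.e. its zeros are orthogonal to roots of the lattice. Gritsenko and Nikulin [8] made this an axiom of their theory and classified the reflective products on the lattices $2H\oplus\langle 2t\rangle$. Further results are due to Scheithauer [19], Ma [14] and Wang [23]. Li and Wang [13] proved that reflective forms with zeros of bounded multiplicity are finite in number up to conjugation.

2) *The product has singular weight*, the least possible one. Borcherds asked whether such products are finite in number [1, Sect. 17]. Wang and Williams [24] showed that they are reflective with simple zeros, so [13] gives a positive answer. Sun, Wang and Williams [20] found that there are exactly 27, up to conjugation, on the lattices $2H\oplus L$.

Without these assumptions there are finitely many paramodular products of a given weight and level [17]. As the level varies, there are infinite families of a fixed weight [9]. One source of such families is clear: a product on a large lattice can be restricted to infinitely many sublattices. We prove that restriction and multiplication are the only sources.

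**Main Theorem.** *For every $k$ there is a finite set of holomorphic automorphic products on lattices $2H\oplus N$ with the following property. Every holomorphic automorphic product of weight at most $k$, on any lattice $2H\oplus L$, is up to a constant a product of restrictions of members of this set along isometric embeddings $L\to N$.*

Here, as in [8], the symmetry group is the discriminant kernel. The theorem extends the finiteness asked for by Borcherds from singular weight to every weight on these lattices.

In §1 we formulate the result precisely and reduce it to two theorems about Jacobi forms of weight zero. In §2 we show that the weight of a product bounds the pole order of its Jacobi form, uniformly in $L$. It follows that the polar terms occupy only $O(\sqrt{\det L})$ of the $\det L$ classes of the discriminant group.

In §3 we recover the larger lattices from this sparseness. Modularity forces the polar terms to have additive structure, and Freiman's theorem locates a progression containing many of them. Integrality of the Fourier coefficients then puts a positive definite quadratic form on the progression. Gluing it to $L$ gives an even lattice $N$ of bounded rank and determinant. Two facts about Fourier coefficients are proved in §4: Appendix.

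The combination of additive combinatorics with integrality is suggested by the proof of Cohen's idempotent theorem by Green and Sanders [5]. Passing from approximate subgroups to a locally compact limit is an idea used by Hrushovski [11].

Our proof of finiteness is not effective, and it does not treat lattices which do not contain $2H$.

## 1. Automorphic products and the finiteness results

### 1.1. Jacobi forms and automorphic products

Let $L$ be an even positive definite lattice of rank $r\ge1$. Put $Q(l)=(l,l)/2$, $D=L^*/L$, $e(x)=\exp(2\pi ix)$ and $q=e(\tau)$. A *nearly holomorphic Jacobi form* of weight $0$ and index $L$ is a holomorphic function
$$\psi(\tau,z)=\sum_{n\gg-\infty,\ l\in L^*}f(n,l)\,q^n e((l,z)),\qquad \tau\in\mathbb H,\ z\in L\otimes\mathbb C,$$
such that, for $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb Z)$ and $x\in L$,
$$\psi\Big(\frac{a\tau+b}{c\tau+d},\frac z{c\tau+d}\Big)=e\Big(\frac{cQ(z)}{c\tau+d}\Big)\psi(\tau,z),\qquad \psi(\tau,z+x\tau)=e(-Q(x)\tau-(x,z))\psi(\tau,z).$$
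We denote by $J(L)$ the group of such forms with integral coefficients.

With a pair $(n,l)$ we always associate the number
$$m=Q(l)-n,$$
and similarly $m_0$ with $(n_0,l_0)$. The coefficient $f(n,l)$ depends only on $m$ and on the class of $l$ in $D$. It is *singular* if $m>0$. The form has *pole order at most $M$* if $f(n,l)=0$ for $m>M$.

The components $h_l(\tau)=\sum_n f(n,l)q^{-m}$ are indexed by $D$. Modularity of $\psi$ is equivalent to
$$h_\gamma(\tau+1)=e(-Q(\gamma))h_\gamma(\tau),\qquad h_\gamma(-1/\tau)=(\tau/i)^{-r/2}|D|^{-1/2}\sum_{\xi\in D}e((\gamma,\xi))h_\xi(\tau).\tag{1.1.1}$$

Let $\widehat O^+(2H\oplus L)$ be the subgroup of $O^+(2H\oplus L)$ acting trivially on $D$. We use coordinates $(\tau,z,\tau')$ on the tube domain of $2H\oplus L$, and order $L^*$ by a generic linear function. The inequality $(n,l,n')>0$ means that $n'>0$, or $n'=0$ and $n>0$, or $n=n'=0$ and $l<0$.

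**Theorem 1.1.1** ([2, Theorem 13.3], [7, Theorem 2.1], [6, Theorem 4.2]). *For $\psi\in J(L)$ define $A,B,C$ by*
$$24A=\sum_l f(0,l),\qquad 2B=\sum_{l>0}f(0,l)\,l,\qquad 2C(z,z)=\sum_l f(0,l)(l,z)^2 .$$
*Then*
$$B_\psi=e(A\tau+(B,z)+C\tau')\prod_{(n,l,n')>0}\big(1-e(n\tau+(l,z)+n'\tau')\big)^{f(nn',l)}$$
*defines a meromorphic automorphic form of weight $f(0,0)/2$ for $\widehat O^+(2H\oplus L)$, with a character or multiplier system. Its divisor consists of rational quadratic divisors, with multiplicities*
$$\operatorname{mul}_\psi(n,l)=\sum_{a\ge1}f(a^2n,al),\qquad Q(l)>n .$$

We call $\psi\ne0$ *effective* if all these multiplicities are non-negative. From now on an *automorphic product* on $2H\oplus L$ means a form $B_\psi$ with $\psi$ effective, considered up to a constant. It is holomorphic and non-constant, so its weight is at least the *singular weight* $r/2$ [1]. By Bruinier's converse theorem [3, Theorem 5.12] and Lemma 4.2.1, these are all the non-constant holomorphic forms for $\widehat O^+(2H\oplus L)$ whose zeros are rational quadratic divisors.

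Let $\iota:L\to N$ be an isometric embedding into an even positive definite lattice, not necessarily primitive. For $\phi\in J(N)$, the form $\iota^*\phi=\phi(\tau,\iota z)\in J(L)$ has coefficients
$$f_{\iota^*\phi}(n,l)=\sum_{y\perp L,\ l+y\in N^*}f_\phi(n,l+y).\tag{1.1.2}$$
Suppose that $f_\phi(0,y)=0$ for all non-zero $y\in N^*$ orthogonal to $L$. Comparing the products, with compatible orderings, gives
$$B_{\iota^*\phi}(\tau,z,\tau')=B_\phi(\tau,\iota z,\tau').\tag{1.1.3}$$
The right side is the *restriction* of $B_\phi$, and it has the same weight as $B_\phi$. See [15] for a more general statement.

### 1.2. The formulation of the classification result

**Definition 1.2.1.** An automorphic product on $2H\oplus L$ is *fundamental* if it is neither a product of two automorphic products on $2H\oplus L$, nor the restriction of an automorphic product along a non-surjective embedding $L\to N$. Two products are *isomorphic* if they correspond under an isomorphism of their lattices $L$.

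**Main Theorem 1.2.2.** *For every $k$ there are, up to isomorphism, only finitely many fundamental automorphic products of weight at most $k$, for all $L$ together. Every automorphic product of weight $k$ is a product of restrictions of fundamental products whose weights add up to $k$.*

If $B_\psi$ is a denominator function, then $f(nn',l)$ is the multiplicity of the root $(n,l,n')$. Thus the first corollary bounds root multiplicities independently of the root lattice.

**Corollary 1.2.3.** *There is a constant $C=C(k)$ such that every automorphic product $B_\psi$ of weight at most $k$ satisfies $f(n,l)=0$ for $m>C$, and $|f(n,l)|\le\exp(C\sqrt{1+|m|})$ for all $(n,l)$.*

The second concerns the paramodular lattices studied in [8].

**Corollary 1.2.4.** *Fix $k\ge3/2$ and $\varepsilon>0$. There are $O(t^{k-1+\varepsilon})$ automorphic products of weight $k$ on $2H\oplus\langle2t\rangle$. All but $O(t^{k-3/2+\varepsilon})$ of them are restrictions of products of singular weight. For $k=12$ their number is $\gg t^{11}$ as $t\to\infty$.*

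The products of singular weight which occur here are listed in [20].

### 1.3. Two theorems about Jacobi forms

Functions on $L^*$ which are periodic under a sublattice of finite index are the locally constant functions on $\widehat L^*=L^*\otimes\widehat{\mathbb Z}$. We use the Haar measure $dl$ of total mass $|D|^{1/2}$ on $\widehat L^*$, and the corresponding norms $\|\cdot\|_p$. For a function on $D$ this gives
$$\int b\,dl=|D|^{-1/2}\sum_{\gamma\in D}b(\gamma).$$

Put $\nu=r/2+1$ and
$$\mathcal X=\{(l,m)\in\widehat L^*\times\mathbb Q_{>0}\mid n=Q(l)-m\in\widehat{\mathbb Z}\},\qquad d\mu=m^\nu\,dl,$$
with counting measure in $m$. The singular coefficients of $\psi$ define a locally constant function $f$ of compact support on $\mathcal X$. Let $\sigma(n)=\sum_{d\mid n}1/d$. The *volume* and the *energy* of $\psi$ are
$$\operatorname{vol}\psi=\int_{\mathcal X}|f|\,\sigma(n)\,d\mu,\qquad E(\psi)=|D|^{-1/2}\sum_{l\in L^*/L}\ \sum_{n<Q(l)}f(n,l)^2 .$$
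Lemma 2.1.1 shows that the volume of an effective form is bounded in terms of $r$ and the weight of $B_\psi$.

**Theorem 1.3.1.** *If $\psi\in J(L)$ and $\operatorname{vol}\psi\le V$, then the pole order and the energy of $\psi$ are bounded in terms of $r$ and $V$ only.*

**Theorem 1.3.2.** *Let $\psi_j\in J(L_j)$ be a sequence of non-zero forms of bounded pole order and bounded energy, where the $L_j$ have the same rank. After passing to a subsequence, there are even positive definite lattices $N_1,\dots,N_p$ and non-zero forms $\phi_i\in J(N_i)$, all independent of $j$, and isometric embeddings $\iota_{ij}:L_j\to N_i$, such that*
$$\psi_j=\iota_{1j}^*\phi_1+\dots+\iota_{pj}^*\phi_p .$$
*For each $R$ and all large $j$, no non-zero vector of $N_i^*$ of length at most $R$ is orthogonal to $\iota_{ij}(L_j)$. If the $\psi_j$ are effective, the $\phi_i$ can be taken effective.*

### 1.4. Proof of Main Theorem 1.2.2 and its corollaries

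Suppose there are infinitely many non-isomorphic fundamental products $B_{\psi_j}$ of weight at most $k$. Their ranks $r$ are at most $2k$, so we may assume that they are equal. By Lemma 2.1.1 and Theorem 1.3.1 we can apply Theorem 1.3.2.

Each $\phi_i$ has only finitely many non-zero coefficients $f_{\phi_i}(0,y)$, so (1.1.3) applies for large $j$. Hence $B_{\psi_j}$ is the product of the restrictions of the $B_{\phi_i}$, and each factor is an automorphic product. Since $B_{\psi_j}$ is fundamental, $p=1$ and $\iota_{1j}$ is an isomorphism. So infinitely many $B_{\psi_j}$ are isomorphic, a contradiction.

For the second assertion we use induction on the weight. As long as possible, replace the given product by one of which it is the restriction along a non-surjective embedding. This process stops: the rank is at most $2k$, and when the rank does not grow the determinant drops. The resulting product is either fundamental or a product of two of smaller weight. This proves Main Theorem 1.2.2.

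Corollary 1.2.3 follows from Lemma 2.1.1, Theorem 1.3.1 and formulae (2.1.1), (2.1.2) below, since $|j_\nu(x)|\le e^{|x|}$ for complex $x$.

A product on $2H\oplus\langle2t\rangle$ is determined by fundamental products of weights $k_1+\dots+k_p=k$ and a vector of norm $2t$ in each of their definite lattices. The $i$-th lattice has rank $r_i\le2k_i$, and it contains $O(t^{\max(0,\,r_i/2-1)+\varepsilon})$ such vectors. The sum of the exponents $\max(0,r_i/2-1)$ is $k-1$ if $p=1$ and $r_1=2k$. In all other cases it is at most $k-3/2$.

Finally, let $N$ be the Leech lattice and $\phi=\Theta_N(\tau,z)/\eta(\tau)^{24}$. Each of the $\gg t^{11}$ vectors $v\in N$ of norm $2t$ gives a restriction of $B_\phi$ of weight $12$. The $q^1$-term of its Jacobi form determines the multiset of numbers $(v,x)$, where $x$ runs over the minimal vectors. So it determines $v$ up to a bounded number of choices. This proves Corollary 1.2.4.

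## 2. Boundedness of the pole order

### 2.1. The exact formula and the weight

Let $S(n,n_0;c)$ be the Kloosterman sum, and put
$$j_\nu(x)=\Gamma(\nu+1)(x/2)^{-\nu}J_\nu(x)=\sum_{p\ge0}\frac{\Gamma(\nu+1)}{p!\,\Gamma(\nu+p+1)}\Big(-\frac{x^2}4\Big)^p .$$
Since $\nu\ge3/2$, the functions $j_\nu(x)$, $xj_\nu(x)$ and $xj_\nu'(x)$ are bounded on $\mathbb R$. Rademacher's method gives, for all $(n_0,l_0)$ including the singular pairs,
$$f(n_0,l_0)=\frac{(2\pi)^{\nu+1}}{\Gamma(\nu+1)}\sum_{c\ge1}\frac1{c^2}\int_{\mathcal X}f(n,l)\,S(n,n_0;c)\,e\Big(-\frac{(l,l_0)}c\Big)\,j_\nu\Big(\frac{4\pi\sqrt{mm_0}}c\Big)\,d\mu .\tag{2.1.1}$$
See Sect. 4.1. In particular, a form is determined by its singular coefficients.

We use Selberg's identity $S(n,n_0;c)=\sum_{d\mid(n,n_0,c)}d\,S(1,nn_0/d^2;c/d)$ and the consequence $S(1,n;c)\ll c^{3/4}$ of Weil's bound [12, Sect. 2.5]. They give, for $Z>0$,
$$\sum_{c>Z}\frac{|S(n,n_0;c)|}{c^2}\ll\sum_{d\mid n}\frac1d\min\big(1,(d/Z)^{1/4}\big)\le\sigma(n).\tag{2.1.2}$$
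The same holds with $n_0$ in place of $n$ on the right.

A quadratic polynomial in one variable with a fixed non-zero leading coefficient has $O(d^{2/3})$ roots modulo $d$. Apply this to $n=Q(l)-m$ along lines parallel to a fixed non-zero vector of $L$. On each compact subset of $\mathcal X$ we get
$$\mu\{d\mid n\}=O(d^{-1/3}),\tag{2.1.3}$$
with a constant depending on $L$ and the subset. So $\operatorname{vol}\psi$ is finite. For fixed $\psi$ and $m_0$, the series (2.1.1) therefore converges uniformly in $l_0$. By continuity it holds for $l_0\in\widehat L^*$.

**Lemma 2.1.1.** *If $\psi$ is effective, then $\operatorname{vol}\psi\ll_r f(0,0)$.*

*Proof.* We have $\sum_c c^{-2}S(n,0;c)=\sigma(n)/\zeta(2)$. By (2.1.1), $f(0,0)$ equals $\int f\sigma\,d\mu$ times a positive constant depending only on $r$. This is a form of the usual expression for the weight by Eisenstein coefficients [3].

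Let $\epsilon_a$ be the Möbius function. Then $f(n,l)=\sum_a\epsilon_a\operatorname{mul}_\psi(a^2n,al)$. The injective map $(l,m)\mapsto(al,a^2m)$ multiplies $\mu$ by $a^{2\nu-r}=a^2$, and $\sigma(n)\le\sigma(a^2n)$. With $W=\int\operatorname{mul}_\psi\,\sigma\,d\mu$ we get
$$0\le\int\operatorname{mul}_\psi(a^2n,al)\,\sigma(n)\,d\mu\le a^{-2}W .$$
Hence $\int f\sigma\,d\mu\ge(2-\zeta(2))W$ and $\operatorname{vol}\psi\le\zeta(2)W$. ∎

### 2.2. Forms of bounded pole order

For a function $b$ on $L^*/cL$ put $\widehat b(l_0)=\int b(l)e(-(l,l_0)/c)\,dl$. The pairing used here is perfect on $L^*/cL$, and Parseval's identity reads
$$\|\widehat b\|_2=c^{-r/2}\|b\|_2 .\tag{2.2.1}$$

Let $I$ be the segment $[i,i+2]\subset\mathbb H$, and let $|h|_I=\max_I|h|$. We shall often use the estimate
$$|a_s|\le e^{2\pi(\alpha+s)}|h|_I\qquad\text{for }h=\sum_{s\in\mathbb Z}a_sq^{\alpha+s},\ \alpha\in\mathbb R .\tag{2.2.2}$$
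In particular, if the $a_s$ are integers and $|h|_I<1$, then $h$ has no terms with negative exponent.

For $t\in\mathbb Z$ let $f_t(l)=f(n,l)$, where $n$ is chosen so that $t<m\le t+1$. This is a function on $D$.

**Lemma 2.2.1.** *Let $\psi\in J(L)$ have pole order at most $M$. There are $C,\delta>0$, depending only on $r$ and $M$, such that*

(a) $\|f_t\|_1\le\|f_t\|_2^2\le e^{C\sqrt{1+|t|}}\int_{\mathcal X}f^2d\mu\le M^\nu e^{C\sqrt{1+|t|}}E(\psi)$;

(b) *$E(\psi)\ge\delta$ if $\psi\ne0$.*

*Proof.* The first inequality in (a) is integrality, and the last is immediate. For the middle one, open the Kloosterman sums in (2.1.1) and expand $j_\nu$ in its power series. The term with modulus $c$, residue $a$ and exponent $p$ has absolute value
$$\ll c^{-2}(p!)^{-2}\big(4\pi^2(1+|t|)\big)^p\,|\widehat b(l_0)|,\qquad b(l)=\sum_{m>0}f(n,l)\,m^{\nu+p}e(an/c).$$
The function $b$ is periodic under $cL$, and $\|b\|_2^2\ll M^{2p}\int f^2d\mu$. Apply (2.2.1) and sum over $a$, $p$ and $c$. The sum over $c$ is $\sum c^{-1-r/2}$, and the sum over $p$ is at most $\exp(4\pi\sqrt{M(1+|t|)})$. This proves (a).

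By (a), $\|h(\tau)\|_1\ll E(\psi)$ locally uniformly in $\tau$. By (1.1.1), also $\|h(\tau)\|_\infty\ll E(\psi)$. If $\psi\ne0$, some singular coefficient is non-zero, so $|h_\gamma|_I\ge1$ for some $\gamma$. This proves (b). ∎

### 2.3. An estimate by Gauss sums

**Lemma 2.3.1.** *Let $b$ be a function on $L^*/cL$, and let $d,A$ be positive integers. Let $\mathcal Y$ be the set of $l_0$ for which $Q(l_0)/d$, taken modulo $1$, lies within $1/(2A)$ of zero. Then*
$$\int_{\mathcal Y}|\widehat b|^2dl_0\ll A^{-1}\|b\|_2^2+(A/d)^{r/2}\|b\|_1^2 .$$

*Proof.* For rational $\theta\ne0$ and $y\in L\otimes\mathbb Q$ we have
$$\Big|\int e\big(\theta Q(l_0)+(y,l_0)\big)\,dl_0\Big|\le|\theta|^{r/2}.\tag{2.3.1}$$
Indeed, by differencing, the squared modulus of the mean value is at most $[L^*:L^*\cap\theta^{-1}L]^{-1}$. Comparing covolumes bounds this by $|\theta|^r/|D|$.

The characteristic function of $\mathcal Y$ is at most $\pi^2/4$ times the Fejér kernel
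$$A^{-1}\sum_{|p|<A}(1-|p|/A)\,e(pQ(l_0)/d).$$
Estimate the term $p=0$ by (2.2.1). In the other terms, expand $|\widehat b|^2$ as a double integral and apply (2.3.1). ∎

### 2.4. Proof of Theorem 1.3.1

Here the implied constants depend only on $r$ and $V$. By (2.1.1) and (2.1.2), we have $f\ll1$ on $\mathcal X$. The support $\Sigma\subset\mathcal X$ of $f$ has $\mu(\Sigma)\le V$, since $f$ is integral.

We want to truncate (2.1.1) uniformly in $L$. The obstacle is that $n$ may have many large divisors. Let $Y(n)$ be the largest $Y\in\{1,2,4,\dots\}$ such that $n$ has at least $Y^{7/8}$ divisors in $[Y,2Y)$. By (2.1.3) and the Borel–Cantelli lemma, $Y(n)$ is finite almost everywhere. We have $\sigma(n)\ll\log2Y(n)$. For a power of two $Y$, estimate (2.1.2) gives
$$\sum_{c>Y^2}c^{-2}|S(n,n_0;c)|\ll Y^{-1/8}\qquad\text{if }Y\ge Y(n)\text{ or }Y\ge Y(n_0).\tag{2.4.1}$$

**Lemma 2.4.1.** *The set $\Sigma_Y=\{(l,m)\in\Sigma\mid Y(n)=Y,\ m\le Y^5\}$ has $\mu(\Sigma_Y)\ll1/Y$.*

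*Proof.* We may assume that $Y$ is large. We first show that, for every $d\ge1$,
$$\mu\big(\Sigma_Y\cap\{d\mid n\}\big)\ll Y^{5\nu+9}d^{-1/4}.\tag{2.4.2}$$
This is trivial unless $d\ge Y^{12}$, which we assume.

Let $P\le Y^5$ be a power of two, possibly with negative exponent. Let $\Sigma'$ be the set of $(l_0,m_0)\in\Sigma_Y$ with $d\mid n_0$ and $P/2<m_0\le P$. Apply (2.1.1) at a point of $\Sigma'$. The moduli $c>Y^2$ contribute $O(Y^{-1/8})$ by (2.4.1). If $c\le Y^2$ and $mP>Y^5$, the argument of $j_\nu$ exceeds $Y^{1/2}$, so these terms contribute $O(Y^{-1/2})$. Since $|f(n_0,l_0)|\ge1$, Cauchy's inequality gives
$$1\ll\sum_{c\le Y^2}\ \sum_{a\in(\mathbb Z/c)^\times}|G_{a,c}(l_0,m_0)|^2,$$
where
$$G_{a,c}(l_0,t)=\int_{mP\le Y^5}f(n,l)\,e\Big(\frac{an-(l,l_0)}c\Big)\,j_\nu\Big(\frac{4\pi\sqrt{mt}}c\Big)\,d\mu .$$

For $G=G_{a,c}$ we have
$$|G(l_0,m_0)|^2\ll\int_{P/2}^P\big(|G(l_0,t)|^2+|t\,\partial_tG(l_0,t)|^2\big)\,\frac{dt}t .$$
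For fixed $t$, both $G$ and $t\,\partial_tG$ have the form $\widehat b(l_0)$, where $b$ is a function on $L^*/cL$ and $b(l)\ll\sum_{0<m\le Y^5/P}|f(n,l)|\,m^\nu$. For a given $l$ the values of $m$ differ by integers, and $f\ll1$. Therefore
$$\|b\|_1\ll1,\qquad\|b\|_2^2\ll\int_{mP\le Y^5}m^\nu(1+m)\,|f|\,d\mu .$$

Put $A=\lceil\sqrt d/P\rceil$, so that $A\le2\sqrt d/P$. Each $l_0$ occurs in at most one point of $\Sigma'$, since $P<d$. At such a point $Q(l_0)/d\equiv m_0/d$ modulo $1$, and $m_0/d\le1/(2A)$. Lemma 2.3.1 now gives
$$\mu(\Sigma')\ll Y^4P^\nu\Big(A^{-1}\!\int_{mP\le Y^5}\!m^\nu(1+m)|f|\,d\mu+(A/d)^{r/2}\Big)\ll\frac{Y^9}{d^{1/2}}\int_{mP\le Y^5}(mP)^\nu|f|\,d\mu+\frac{Y^4P}{d^{1/4}} .$$
Summing over $P$ proves (2.4.2).

Fix an integer $B\ge8(5\nu+11)$. At each point of $\Sigma_Y$ there are at least $Y^{7B/8}$ tuples of $B$ divisors of $n$ in $[Y,2Y)$. The number of tuples with a given least common multiple $d\le(2Y)^B$ is $\ll Y$, by the divisor bound. Hence
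$$Y^{7B/8}\mu(\Sigma_Y)\ll Y^{5\nu+10}\sum_{d\le(2Y)^B}d^{-1/4}\ll Y^{5\nu+10+3B/4}.$$
This proves the lemma. ∎

Now let $m_0\ge1$, and let $Z$ be a power of two. We estimate the part $c>Z^2$ of (2.1.1) by dividing the domain of integration into three parts.

- The points with $Y(n)\le Z$ contribute $O(Z^{-1/8})$, by (2.4.1).
- The sets $\Sigma_Y$ with $Y>Z$ contribute $O(\sum_{Y>Z}Y^{-1}\log Y)$, by Lemma 2.4.1. Here $Y$ runs over powers of two.
- At the remaining points, $Y=Y(n)>Z$ and $m>Y^5$. For $c>Y^2$ we use (2.4.1). For $c\le Y^2$ the factor $j_\nu$ is $O(Y^{-1/2})$.

The total is $O(Z^{-1/8})$. Fix $Z=Z(r,V)$ which makes it less than $1/4$.

Choose $f(n_0,l_0)\ne0$ with $m_0$ maximal, and suppose $m_0\ge1$. Put $T=(Z^2)!$. Then $f(n_0-T,l_0)=0$. Replacing $n_0$ by $n_0-T$ does not change the Kloosterman sums with $c\le Z^2$. It changes each factor $j_\nu$ by $O(T/m_0)$, since $xj_\nu'(x)$ is bounded. Thus
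$$1\le|f(n_0,l_0)-f(n_0-T,l_0)|\le\tfrac12+O(T/m_0),$$
and $m_0$ is bounded. Finally $\int f^2d\mu\ll1$, so Lemma 2.2.1(a) bounds $E(\psi)=\sum_{t\ge0}\|f_t\|_2^2$. This proves Theorem 1.3.1.

## 3. Construction of the larger lattices

### 3.1. The inductive step in the proof of Theorem 1.3.2

Fix a non-principal ultrafilter on the set of indices $j$. In this section all limits are taken along it, and assertions are meant to hold for a set of $j$ belonging to it. Implied constants are independent of $j$. We usually omit $j$ from the notation.

Put $\Delta=|D|^{1/2}$. A property holds for *most* elements of a set if it fails for only $o(\Delta)$ of them. The sequence $\psi=(\psi_j)$ is *almost effective* if, for each $\varepsilon>0$, most $\gamma\in D$ satisfy $\operatorname{mul}_\psi(n,l)\ge0$ whenever $l\in\gamma$ and $m\ge\varepsilon$.

**Proposition 3.1.1.** *Let $\psi_j\in J(L_j)$ be non-zero forms of pole order at most $M$ and of bounded energy, where the $L_j$ have rank $r$. There are a fixed lattice $N$, a fixed non-zero $\phi\in J(N)$ of pole order at most $M$, and embeddings $\iota=\iota_j:L_j\to N$, such that:*

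(a) *for each $R$, no non-zero vector of $N^*$ of length at most $R$ is orthogonal to $\iota(L)$;*

(b) *$\lim E(\psi-\iota^*\phi)\le\lim E(\psi)-\delta$, with $\delta=\delta(r,M)$ from Lemma 2.2.1;*

(c) *if $\psi$ is almost effective, then $\phi$ is effective and $\psi-\iota^*\phi$ is almost effective.*

The remainder $\psi-\iota^*\phi$ again has pole order at most $M$, so we can repeat the step with the same $\delta$. By (b) the remainder is zero after finitely many steps. This gives Theorem 1.3.2. The rest of the section proves the proposition.

Put $w(\xi)=\sum_n|f(n,l)|\exp(-|m|^{3/4})$ for $l\in\xi\in D$. By Lemma 2.2.1(a) and (1.1.1),
$$\|w\|_1\ll1,\qquad h_\xi(\tau)\ll w(\xi),\qquad\|h(\tau)\|_\infty\ll1,\tag{3.1.1}$$
locally uniformly in $\tau$.

### 3.2. A progression in the discriminant group

We use the theorems of Balog–Szemerédi–Gowers and Freiman–Green–Ruzsa in the following combined form ([21, Theorems 2.31 and 5.44], [4]). Suppose that a finite subset $A$ of an abelian group has at least $c|A|^3$ solutions of $a_1+a_2=a_3+a_4$. Then $\gg_c|A|$ elements of $A$ lie in a set
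$$\gamma+D_0+\{t_1v_1+\dots+t_dv_d\mid t_i\in\mathbb Z,\ 0\le t_i<n_i\},\tag{3.2.1}$$
where $D_0$ is a finite subgroup, $d\ll_c1$ and $|D_0|n_1\cdots n_d\ll_c|A|$.

Consider sequences of triples $(\Lambda,\pi,\kappa)$. Here $\Lambda$ is a finitely generated abelian group, $\pi:\Lambda\to D$ is a homomorphism, and $\kappa:\Lambda\to\mathbb R^d$ is a homomorphism with finite kernel whose image is a lattice of full rank. The dimension $d\ge0$ is independent of $j$. Put $\Lambda(R)=\{x\in\Lambda: |\kappa x|\le R\}$. Covering a ball by smaller balls gives $|\Lambda(R)|\ll_R|\Lambda(1)|$.

**Lemma 3.2.1.** *There are $\varepsilon_0\in(0,1)$ and a sequence of triples such that:*

(F1) *$\kappa\Lambda$ has a basis tending to zero, and the image under $\kappa$ of $\Delta^{-1}$ times counting measure tends to $\rho\,du$ with $0<\rho<\infty$;*

(F2) *for each $R$, the map $\pi$ is injective on $\Lambda(R)$;*

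(F3) *a translate of $\pi\Lambda(1)$ contains $\gg\Delta$ elements $\gamma$ with $|h_\gamma|_I\ge\varepsilon_0$.*

*Proof.* The mean of $\|h(\tau)\|_2^2$ over $I$ is at least $E(\psi)\ge\delta$. Choose $\tau\in I$ such that $h=h(\tau)$ has $\|h\|_2^2\ge\delta$. Its Fourier transform on $D$ satisfies $\|\widehat h\|_1\ll1$, by (1.1.1) and (3.1.1). Hölder's inequality $\|\widehat h\|_2^2\le\|\widehat h\|_1^{2/3}\|\widehat h\|_4^{4/3}$ gives $\|\widehat h\|_4\gg1$.

Let $A=\{\gamma:|h_\gamma|\ge\varepsilon_0\}$. The part of $h$ outside $A$ has $L^{4/3}$-norm $O(\varepsilon_0^{1/4})$. For small fixed $\varepsilon_0$, the Hausdorff–Young inequality therefore gives $\|\widehat{h1_A}\|_4\gg1$. Since $h$ is bounded, $A$ has $\gg\Delta^3$ additive quadruples. Also $|A|\ll\Delta$, since $\|h\|_1\ll1$. So $|A|\asymp\Delta$, and we obtain a set (3.2.1).

Take $\Lambda=D_0\times\mathbb Z^d$ with the evident $\pi$, and let $\kappa$ have coordinates $t_i/(dn_i)$. This triple satisfies (F3) and $|\Lambda(1)|\ll\Delta$. Among all sequences with these two properties choose one with $d$ minimal. The following reduction is of the kind used in [22]. Dividing by $\ker\pi\cap\ker\kappa$, we assume that this intersection is zero.

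Suppose that $0\ne x\in\Lambda(R)$ and $\pi x=0$. Replacing $x$ by a multiple, we may assume $1\le|\kappa x|\le R+2$. Consider $\Lambda/\mathbb Zx$, with $\kappa$ followed by the orthogonal projection along $\kappa x$. Its unit ball contains the image of $\Lambda(1)$ and lies in the image of $\Lambda(R+3)$. This contradicts minimality and proves (F2).

Suppose that the lattice dual to $\kappa\Lambda$ has a non-zero vector $y$ of bounded length. Then $\Lambda(1)$ meets boundedly many cosets of $\Lambda_1=\{x:(y,\kappa x)=0\}$. So $(\Lambda_1,\pi,\kappa/2)$ has both properties in dimension $d-1$, again a contradiction. Hence the minimum of the dual lattice tends to infinity, and a reduced basis of $\kappa\Lambda$ tends to zero. Since $|\Lambda(1)|\asymp\Delta$, we get (F1). ∎

The group $\ker\kappa$ embeds in $D$, so $\Lambda$ has at most $r+d$ generators. For fixed $s\ge1$, the subgroup $s\Lambda$ therefore has bounded index and again satisfies (F1) and (F2).

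### 3.3. Limits of the components along the progression

Let $\mathbb T$ be the unit circle. Let $\mathcal O$ be the space of holomorphic functions on $\mathbb H$, with locally uniform convergence.

**Lemma 3.3.1.** *There are characters $\chi_1,\chi_2,\dots$ of $\Lambda$ such that $\varpi=(\kappa,\chi_1,\chi_2,\dots):\Lambda\to\mathbb R^d\times\mathbb T^\infty$ has the following property. For every sequence $\gamma=(\gamma_j)$, $\gamma_j\in D_j$, there is a continuous map $F_\gamma:\mathbb R^d\times\mathbb T^\infty\to\mathcal O$, independent of $j$, with*
$$\lim\ \Delta^{-1}\sum_{x\in\Lambda(R)}\big|h_{\gamma+\pi x}(\tau)-F_\gamma(\varpi x)(\tau)\big|^2=0\tag{3.3.1}$$
*for every $R$, locally uniformly in $\tau$. The maps $F_\gamma$ are uniformly equicontinuous.*

*Proof.* This is a version of Wiener's lemma on the atoms of a measure. By (1.1.1),
$$h_{\gamma+\pi x}(\tau)=\int_D e((\pi x,\xi))\,b(\xi)\,d\xi,\qquad b(\xi)=(\tau/i)^{r/2}e((\gamma,\xi))\,h_\xi(-1/\tau)\ll w(\xi).\tag{3.3.2}$$
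Define the distance between $\xi,\xi'\in D$ as the least $|y|$, $y\in\mathbb R^d$, such that $e((\pi x,\xi-\xi'))=e((y,\kappa x))$ for all $x\in\Lambda$. It is infinite if there is no such $y$.

For each $s=1,2,\dots$ choose a maximal family of points, at mutual distances greater than $2$, whose closed unit balls have $w\,d\xi$-measure greater than $1/s$. There are $O(s)$ such points. Let $\chi_1,\chi_2,\dots$ list the characters $e((\pi x,\xi))$ of the chosen points $\xi$, stage by stage. We insert trivial characters so that the length of each stage is independent of $j$.

Let $U_s$ be the union of the closed balls of radius $2$ around the points chosen up to stage $s$. When $\xi$ is first covered, fix a representation
$$e((\pi x,\xi))=\chi_{p(\xi)}(x)\,e((y(\xi),\kappa x)),\qquad|y(\xi)|\le2 .$$
Put
$$F_{\gamma,s}(u,\omega)=\lim\int_{U_s}\omega_{p(\xi)}\,e((y(\xi),u))\,b(\xi)\,d\xi .$$
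These integrals depend on finitely many coordinates, with Lipschitz constants independent of $j$ and $\gamma$. The numbers $W_s=\lim\int_{U_s}w$ increase and are bounded, and $F_{\gamma,s'}-F_{\gamma,s}\ll W_{s'}-W_s$ for $s'>s$. So $F_{\gamma,s}$ converges as $s\to\infty$, uniformly in $\gamma,u,\omega$. The limits $F_\gamma$ are uniformly equicontinuous.

It remains to estimate the part of (3.3.2) outside $U_s$. Choose a Schwartz function $\theta\ge0$ with $\theta(u)\ge1$ for $|u|\le R$ and with Fourier transform supported in the unit ball. The sum $\Delta^{-1}\sum_x\theta(\kappa x)e((\pi x,\xi-\xi'))$ is bounded. By Poisson summation it vanishes if $\xi$ and $\xi'$ are at distance greater than $1$. For $\xi\notin U_s$, the unit ball around $\xi$ has $w\,d\xi$-measure at most $1/s$. Hence
$$\Delta^{-1}\sum_x\theta(\kappa x)\Big|\int_{D\setminus U_s}e((\pi x,\xi))\,b(\xi)\,d\xi\Big|^2\ll_R\frac1s .$$
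Letting $s\to\infty$ proves (3.3.1). ∎

The functions in (3.3.1) are holomorphic in $\tau$. So, on any compact subset of $\mathbb H$, $h_{\gamma+\pi x}$ is as close as we wish to $F_\gamma(\varpi x)$ for most $x\in\Lambda(R)$.

Let $G$ be the group of limits of $\varpi x_j$ with $\kappa x_j$ bounded; we write it additively. The image under $\varpi$ of $\Delta^{-1}$ times counting measure has a non-zero limit, which is supported on $G$ and invariant under $G$. Thus $G$ is closed, and the limit is a Haar measure on $G$. In particular, every neighbourhood of a point of $G$ contains $\varpi x$ for $\gg\Delta$ elements $x$. Also, all points of $\varpi\Lambda(R)$ lie within $o(1)$ of $G$.

The projection $G\to\mathbb R^d$ is surjective, with compact kernel $K$. Such an extension of abelian groups splits, and we write $G=\mathbb R^d\times K$. We shall use two operations:

- Replacing $\gamma$ by $\gamma+\pi x$, where $\varpi x\to g$, translates $F_\gamma|_G$ by $g$.
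- Replacing $\Lambda$ by $s\Lambda$ preserves (3.3.1) and replaces $K$ by $sK$.

### 3.4. Integrality and the quadratic form

Let $\mathcal S\subset\mathcal O$ be the set of series $\sum_{s\in\mathbb Z}a_sq^{\alpha+s}$ with $\alpha\in\mathbb R$, $a_s\in\mathbb Z$, and no exponents below $-M$. It is closed and contains all $h_\gamma$. Hence $F_\gamma(G)\subset\mathcal S$. Integrality is used through the following observation.

(∗) *Let $F$ be a continuous map from a connected space to $\mathcal S$. If $F(\tau+1)=e(\alpha)F(\tau)$ for a continuous real function $\alpha$ on this space, then $q^{-\alpha}F$ is constant.*

Indeed, the Fourier coefficients of $q^{-\alpha}F$ are continuous and integral.

**Lemma 3.4.1.** *Every $F_\gamma|_G$ is invariant under the identity component $K^0$ of $K$.*

*Proof.* Put $F=F_\gamma$. On the open set $G_1=\{F\ne0\}\subset G$, the relation $F(\tau+1)=e(\alpha)F(\tau)$ defines a continuous function $\alpha:G_1\to\mathbb R/\mathbb Z$.

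We claim that the third difference of $\alpha$ vanishes on every cube $g+\sum\epsilon_ig_i$, $\epsilon\in\{0,1\}^3$, with vertices in $G_1$. Choose $x,x_1,x_2,x_3\in\Lambda$ independently at random, with images under $\varpi$ near $g,g_1,g_2,g_3$. With probability $1-o(1)$, the function $h_{\gamma+\pi v}$ is close to $F(\varpi v)$ at all eight vertices $v=x+\sum\epsilon_ix_i$. Then the numbers $-Q(\gamma+\pi v)$ are close to the corresponding values of $\alpha$. The third differences of $Q$ vanish, and the claim follows.

Let $g\in G_1$, and let $p:\mathbb R\to K$ be a one-parameter subgroup. On the maximal interval around $0$ where $g+p(t)\in G_1$, lift $\alpha$ to a continuous real function $\alpha(t)$. Its third differences vanish, so it is a polynomial. By (∗),
$$F(g+p(t))=q^{\alpha(t)-\alpha(0)}F(g).$$
The right side does not tend to zero at a finite endpoint, so the interval is $\mathbb R$. Since $K$ is compact, $p(t)\to0$ along some sequence $t\to\infty$. Along it $\alpha(t)\to\alpha(0)$, so $\alpha$ is constant.

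The union of the one-parameter subgroups is dense in $K^0$. Hence $F$ is constant on each coset of $K^0$ which meets $G_1$. It is zero on the other cosets. ∎

**Lemma 3.4.2.** *After replacing $\Lambda$ by $s\Lambda$ for a suitable $s$, the following hold.*

(a) *There is a sequence $\gamma^0$ with $|F_{\gamma^0}(0)|_I\ge\varepsilon_0$.*

(b) *$|F_\gamma(g+k)-F_\gamma(g)|_I\le\varepsilon_0/2$ for all $\gamma$, all $g\in G$ and all $k\in K$.*

(c) *If $|F_\gamma(g)|_I\ge\varepsilon_0$ for some $g\in G$, then*
$$-Q(\gamma+\pi x)\equiv\alpha_j(\kappa x)\pmod 1\qquad\text{for all }x\in\Lambda,$$
*where $\alpha_j$ is a real polynomial of degree at most $2$ with bounded coefficients.*

*Proof.* Before changing $\Lambda$, property (F3) gives $\gamma$ and $g$ with $|F_\gamma(g)|_I\ge\varepsilon_0$. Translating $g$ to $0$ gives (a), which then persists for every $s$.

Put $\eta=10^{-5}\varepsilon_0$. The group $K/K^0$ is profinite, so $sK$ lies in any given neighbourhood of $K^0$ for a suitable $s$. By Lemma 3.4.1 and equicontinuity, there are $s$ and $\varepsilon>0$ such that
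$$|F_\gamma(g+(u,k))-F_\gamma(g)|_I<\eta\qquad(|u|\le\varepsilon,\ k\in sK)$$
for all $\gamma$ and $g$. Replace $\Lambda$ by $s\Lambda$. This gives (b).

In (c) we may assume $g=0$. For most $x\in\Lambda(\varepsilon)$ we have $|h_{\gamma+\pi x}-F_\gamma(0)|_I<2\eta$. Compare the values at $\tau$ and $\tau+1$, where $|F_\gamma(0)|$ is maximal on $I$. We find a constant $\alpha_0$ such that
$$P(x)=-Q(\gamma+\pi x)-\alpha_0\in\mathbb R/\mathbb Z$$
is within $10^{-3}$ of zero for most $x\in\Lambda(\varepsilon)$.

Given any $x\in\Lambda(\varepsilon/2)$, choose $x_1,x_2,x_3\in\Lambda(\varepsilon/6)$ at random. With probability $1-o(1)$, uniformly in $x$, the other seven vertices of the cube at $x$ satisfy this bound. Since the third differences of $P$ vanish, $P(x)$ is within $10^{-2}$ of zero for *every* $x\in\Lambda(\varepsilon/2)$.

The small real lift of $P$ on $\Lambda(\varepsilon/2)$ therefore has vanishing third differences. In particular, it is constant on cosets of the finite group $\ker\kappa$. The ball of radius $\varepsilon/2$ contains a box adapted to a reduced basis of $\kappa\Lambda$, and this box contains a ball of radius $\gg\varepsilon$ around $0$. On the lattice points of the box the lift is a polynomial $\alpha$ of degree at most $2$. Its coefficients are bounded, because these points become dense.

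Finally, $P-\alpha\circ\kappa:\Lambda\to\mathbb R/\mathbb Z$ has vanishing third differences. It is zero on sums of at most two elements of a generating set of $\Lambda$, so it is zero identically. ∎

### 3.5. The lattice $N$

Apply Lemma 3.4.2(c) to $\gamma^0$, and put $\alpha=\lim\alpha_j$. By (∗),
$$F_{\gamma^0}(u,k)=q^{\alpha(u)-\alpha(0)}F_{\gamma^0}(0,k).$$
By (F2) and $\|h(\tau)\|_2\ll1$, this non-zero function is square integrable on $G$ for each $\tau$. Hence $\exp(-4\pi\alpha)$ is integrable on $\mathbb R^d$, and the quadratic part of $\alpha$ is positive definite.

Change $\kappa$ by linear maps with an invertible limit, so that the quadratic part of $\alpha_j$ becomes $Q(u)=|u|^2/2$. For some bounded $y$ we then have
$$\big[Q(\pi x)+Q(\kappa x)\big]+\big[(\gamma^0,\pi x)+(y,\kappa x)\big]\equiv0\pmod1 .$$
Comparing $x$ and $-x$ shows that twice the second bracket is zero modulo $1$. Replace $\Lambda$ by $2\Lambda$, which preserves Lemma 3.4.2. Then
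$$Q(\pi x)+Q(\kappa x)\equiv0\pmod1\qquad(x\in\Lambda).\tag{3.5.1}$$
From now on $\rho$, $G$ and $K$ refer to this final triple. Define
$$N=\{\,l+\kappa x\mid l\in L^*,\ x\in\Lambda,\ l+L=\pi x\,\}\subset(L\otimes\mathbb R)\oplus\mathbb R^d .$$
This is a positive definite lattice of rank $r+d$ containing $L$, and it is even by (3.5.1). Its covolume is $\Delta\operatorname{covol}(\kappa\Lambda)/|\ker\kappa|$, which tends to $1/\rho$. Since $\det N$ is an integer, it equals $\rho^{-2}$.

There are finitely many lattices of a given rank and determinant. So we may identify $N$ with a lattice independent of $j$. Let $\iota:L\to N$ be the inclusion.

We have $N/L=\Lambda$. Put $\Lambda'=N^*/L$, which contains $\Lambda$ with index $\det N$. The maps $\pi$ and $\kappa$ extend to $\Lambda'$ by $\pi(l+y)=l+L$ and $\kappa(l+y)=y$, and together they are injective. Multiplying by $\det N$, we see that (F2) holds for $\Lambda'$. This proves Proposition 3.1.1(a).

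**Lemma 3.5.1.** *If $|F_\gamma(g)|_I\ge\varepsilon_0$ for some $g\in G$, then $\gamma\in\pi\Lambda'(R)$ for some $R$.*

*Proof.* By Lemma 3.4.2(c) and (3.5.1), we have $(\gamma,\pi x)\equiv-\alpha'(\kappa x)$. Here $\alpha'$ is a polynomial of degree at most $2$ with bounded coefficients and $\alpha'(0)=0$. Its second differences along a short basis of $\kappa\Lambda$ are integers tending to zero, so they vanish. Thus $\alpha'(u)=(y,u)$ with $y$ bounded, and $l+y\in N^*$ for $l\in\gamma$. ∎

### 3.6. The Jacobi form of index $N$

For each class $\beta\in N^*/N=\Lambda'/\Lambda$ choose $x_\beta\in\beta$ with $\kappa x_\beta\to0$, and put $F_\beta=F_{\pi x_\beta}$. For $x\in\beta$ we have $-Q(\pi x)\equiv Q(\kappa x)-Q(\beta)$. By (∗),
$$F_\beta(u,k)=q^{Q(u)}F_\beta(0,k),\tag{3.6.1}$$
and $F_\beta(0,k)$ has exponents in $-Q(\beta)+\mathbb Z$.

Let $g_\beta$ be the mean of $F_\beta(0,k)$ over $K$. By Lemma 3.4.2(b) and (2.2.2), the terms of $F_\beta(0,k)$ with negative exponent do not depend on $k$. So they are also the terms of $g_\beta$ with negative exponent, and their coefficients are integers.

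By Lemma 3.5.1, $F_{\gamma^0}$ is a translate of some $F_\beta$. For this $\beta$, (3.6.1) gives $|F_\beta(0,k)|_I\ge\varepsilon_0$ for some $k$. Hence $g_\beta\ne0$, by Lemma 3.4.2(b).

We now check modularity. For a Schwartz function $\theta$ on $\mathbb R^d$, formulae (3.1.1), (3.3.1) and (3.6.1) give
$$\lim\ \Delta^{-1}\sum_{x\in\beta}\theta(\kappa x)h_{\pi x}(\tau)=\rho\,g_\beta(\tau)\int\theta(u)\,e(\tau Q(u))\,du .\tag{3.6.2}$$
Put $\widehat\theta(y)=\int\theta(u)e(-(u,y))\,du$. Poisson summation on $\Lambda$ gives, for $\xi\in D$,
$$\Delta^{-1}\sum_{x\in\beta}\theta(\kappa x)\,e((\pi x,\xi))=\rho\sum_{\beta'}e((\beta,\beta'))\sum_{x'\in\beta',\ \pi x'=\xi}\widehat\theta(\kappa x').$$
Multiply by $(\tau/i)^{-r/2}\Delta^{-1}h_\xi(\tau)$, sum over $\xi$, and use (1.1.1) on the left. Then apply (3.6.2) to both sides. Since
$$\int\widehat\theta(y)\,e(\tau Q(y))\,dy=(\tau/i)^{-d/2}\int\theta(u)\,e(-Q(u)/\tau)\,du,$$
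we obtain
$$g_\beta(-1/\tau)=(\tau/i)^{-(r+d)/2}(\det N)^{-1/2}\sum_{\beta'}e((\beta,\beta'))\,g_{\beta'}(\tau).$$

Thus the $g_\beta$ satisfy (1.1.1) for $N$. They are the components of a non-zero Jacobi form $\phi$ of weight $0$, index $N$ and pole order at most $M$. Its singular coefficients are integers, so $\phi\in J(N)$ by Lemma 4.2.1.

### 3.7. End of the proof of Proposition 3.1.1

Put $\psi'=\psi-\iota^*\phi$ and $Z=\pi\Lambda'(\sqrt{2M})$. For a singular pair $(n,l)$, only vectors with $|y|\le\sqrt{2M}$ contribute to (1.1.2). So the singular coefficients of $\iota^*\phi$ vanish outside $Z$. By (F2) for $\Lambda'$, we also have, for each $R$,
$$f_{\iota^*\phi}(n,l)=f_\phi(n,l+y)\qquad\text{if }l+y\in N^*,\ |y|\le R,\ n<Q(l).\tag{3.7.1}$$

**Lemma 3.7.1.** *For every sequence $\gamma$ and every $R$, all singular coefficients of $\psi'$ vanish at most elements of $\gamma+\pi\Lambda(R)$.*

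*Proof.* Suppose first that $\gamma\in\pi\Lambda'(R')$ for some $R'$. The set then lies in $\pi(x_\beta+\Lambda(R''))$ for some $\beta$ and $R''$. By (3.6.1), for most $x\in x_\beta+\Lambda(R'')$ there is $k\in K$ with
$$|q^{-Q(\kappa x)}h_{\pi x}-F_\beta(0,k)|_I<1 .$$
Both series have integral coefficients and exponents in $-Q(\beta)+\mathbb Z$. So $q^{-Q(\kappa x)}h_{\pi x}$ and $g_\beta$ have the same terms with negative exponent. Now use (3.7.1).

Otherwise $\gamma+\pi\Lambda(R)$ misses $Z$, and Lemma 3.5.1 gives $|F_\gamma|_I<\varepsilon_0<1$ on $G$. Then $|h_{\gamma+\pi x}|_I<1$ for most $x\in\Lambda(R)$. At these elements neither $\psi$ nor $\iota^*\phi$ has a non-zero singular coefficient. ∎

*Proof of (b).* The set $Z$ is covered by boundedly many sets $\gamma+\pi\Lambda(R)$. The singular coefficients of $\psi$ and $\iota^*\phi$ are bounded, by (3.1.1) and (3.7.1). Hence Lemma 3.7.1 gives
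$$E(\psi')=E(\psi)-E(\iota^*\phi)+o(1).$$
The form $\phi$ has a non-zero singular coefficient at some class $\beta$. Applying (3.7.1) at $x_\beta$ shows that $\iota^*\phi\ne0$. So $E(\iota^*\phi)\ge\delta$, by Lemma 2.2.1(b).

*Proof of (c).* Let $\psi$ be almost effective. Fix a class $\beta$ and a number $m'>0$ with $m'\equiv Q(\beta)$. There are $\gg\Delta$ elements $x\in\beta$ with $Q(\kappa x)\le m'/2$. Represent such an $x$ by $l+y\in N^*$, and put $n=Q(l+y)-m'$. Then $Q(l)-n\ge m'/2$.

Only $a\le\sqrt{2M/m'}$ contribute to $\operatorname{mul}_\psi(n,l)$ and $\operatorname{mul}_\phi(n,l+y)$. For each such $a$, the map $x\mapsto a\pi x$ has bounded fibres on our set, by (F2) and because $D$ has at most $r$ generators. By Lemma 3.7.1 and (3.7.1), most $x$ therefore satisfy
$$\operatorname{mul}_\phi(n,l+y)=\operatorname{mul}_\psi(n,l)\ge0 .$$
The left side depends only on $\beta$ and $m'$. So $\phi$ is effective.

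Finally fix $\varepsilon>0$. For $m\ge\varepsilon$, only $a\le A=\sqrt{M/\varepsilon}$ contribute to the multiplicities of $\psi$ and $\psi'$. Let $Z_1$ be the set of $\gamma\in D$ with $a\gamma\in Z$ for some $a\le A$. Outside $Z_1$ these multiplicities of $\psi$ and $\psi'$ agree.

The subgroup $a\Lambda$ has bounded index in $\Lambda'$, so $Z$ is covered by boundedly many translates of $a\pi\Lambda(R)$ for some $R$. Multiplication by $a$ on $D$ has fibres of size at most $a^r$. Hence $Z_1$, and each $aZ_1$ with $a\le A$, is covered by boundedly many translates of some $\pi\Lambda(R)$. By Lemma 3.7.1, for most $\gamma\in Z_1$ the singular coefficients of $\psi'$ vanish at every $a\gamma$ with $a\le A$. At these $\gamma$ the multiplicities of $\psi'$ with $m\ge\varepsilon$ are zero. So $\psi'$ is almost effective.

This proves Proposition 3.1.1 and Theorem 1.3.2.

## 4. Appendix: On Fourier coefficients of Jacobi forms of weight zero

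In this section $\psi$ is a fixed nearly holomorphic Jacobi form of weight $0$ and index $L$, with complex coefficients.

### 4.1. Proof of the exact formula (2.1.1)

We follow Rademacher [18]. Let $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in SL_2(\mathbb Z)$ with $c>0$, and write $\tau=-d/c+it/c^2$. The image of $\tau$ is $a/c+i/t$, and the modular transformation law becomes
$$\psi(\tau,z)=\sum_{l\in L^*}h_l(a/c+i/t)\,e(aQ(l)/c)\,\exp\big(-2\pi Q(cz-l)/t\big).$$
Take the $l_0$-th Fourier coefficient in real $z$, which is a Gaussian integral, and multiply by $q^{-n_0}$. We get
$$q^{m_0}h_{l_0}(\tau)=t^{r/2}e^{-2\pi m_0t/c^2}\int\sum_m f(n,l)\,e\Big(\frac{an+dn_0-(l,l_0)}c\Big)\,e^{2\pi m/t}\,dl .$$
Here $m$ runs over $Q(l)+\mathbb Z$. For fixed $m$ and a fixed class of $l$ in $D$, the integral is a normalized Gauss sum on $L/cL$. By differencing, this Gauss sum is $O_L(c^{-r/2})$.

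The integral of the left side from $i$ to $i+1$ is $f(n_0,l_0)$. Integrate along the Ford arcs with $c\le Z$. In the variable $t$, each is an arc of the circle $\operatorname{Re}(1/t)=1$ with endpoints of size $O(c/Z)$.

For the terms with $m\le0$, replace the arc by its chord. For those with $m>0$, complete it to the whole circle. Each arc gives an error $O(c^{-2-r/2}(c/Z)^{r/2+1})$, so the total error is $O(Z^{-r/2})$, whatever the sign of $m_0$. With $u=1/t$, the integral over the whole circle is
$$\frac1{ic^2}\int_{1-i\infty}^{1+i\infty}u^{-\nu-1}\exp\Big(2\pi mu-\frac{2\pi m_0}{c^2u}\Big)du=\frac{(2\pi)^{\nu+1}m^\nu}{c^2\,\Gamma(\nu+1)}\,j_\nu\Big(\frac{4\pi\sqrt{mm_0}}c\Big).$$
Summing over $d$ modulo $c$ and letting $Z\to\infty$ gives (2.1.1).

### 4.2. Integrality of the coefficients

For $r=1$ the following statement appears in [9, Sect. 3].

**Lemma 4.2.1.** *If the singular coefficients of $\psi$ are integers, then all its coefficients are integers.*

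*Proof.* Spaces of modular forms for the Weil representation have bases with integral Fourier coefficients [16, Theorem 5.6]. Multiplying by a power of $\eta^{24}$ extends this to forms of bounded pole order. A form is determined by its singular coefficients, so those of $\psi$ force all its coefficients to be rational with a common denominator.

It is therefore enough to prove the following. If $\psi\in J(L)$ has all singular coefficients divisible by a prime $p$, then $\psi\equiv0\pmod p$.

Let $\mathfrak p$ be a prime above $p$ in the ring of algebraic integers. Take $x\in L\otimes\mathbb Q$ with denominator prime to $p$, and put $u(\tau)=\psi(\tau,x)$. Then
$$u\Big(\frac{a\tau+b}{c\tau+d}\Big)=\sum_{n,l}f(n,l)\,e\big(cdQ(x)+d(l,x)\big)\,q^{Q(l+cx)-m}.$$
There are finitely many such functions. Their coefficients are algebraic integers, and negative exponents occur only for $m>0$.

Their elementary symmetric functions are thus polynomials in the modular invariant $j(\tau)$ with no pole modulo $\mathfrak p$. So they are constant modulo $\mathfrak p$. The power series $u$ modulo $\mathfrak p$ is then algebraic over the field of constants, hence constant.

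It follows that $\sum_lf(n,l)e((l,x))\equiv0\pmod{\mathfrak p}$ for $n\ne0$ and all such $x$. By independence of characters, $p\mid f(n,l)$ for $n\ne0$. Every coefficient equals one with $n\ne0$, as we see by translating $l$ by a long vector of $L$. ∎
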